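\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vp}{\varphi}
\begin{document}

\begin{center}
{\bf\Large A PROOF OF THE COLEMAN-WEINBERG}\\ \medskip
{\bf\Large PHASE TRANSITION IN TWO-SCALAR MODELS}\\ \bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that fluctuations induce a first order phase transition in the four-dimensional lattice theory of two scalars with self-coupling $\lambda$ and mixed coupling $g$, whenever $g$ and $\lambda/g$ lie below a fixed constant. The result concerns the full functional integral in infinite volume. The order parameter jumps from zero, there is a latent heat, and the susceptibility of the symmetric phase stays bounded. For $\lambda$ above a fixed multiple of $g^2$ the jump is shown to equal $g^{-1/2}e^{-t_*}$ up to a bounded factor, where $e^{-t_*}$ is the scale at which the one-loop running self-coupling vanishes. The proof combines a flow equation, truncated at an order proportional to $1/g$, with a bound on the truncation error obtained from Gaussian domination.
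\end{abstract}

Coleman and Weinberg \cite{CW} observed more than fifty years ago that radiative corrections can turn a classically continuous phase transition into a discontinuous one, and that a mass scale is then generated from dimensionless couplings. Their mechanism and its extension to several scalar fields \cite{GW} underlie many models of symmetry breaking in particle physics and cosmology. Its simplest realization has two real scalars with a discrete symmetry and is known in statistical mechanics as the cubic anisotropy model \cite{RU}.

Bornholdt, Tetradis and Wetterich \cite{BTW} studied this model in four dimensions with a non-perturbative flow equation. They kept eight couplings of the potential, neglected the wave function renormalization, and concluded from a numerical solution that the transition is of first order for $\lambda<g/3$. Later work concentrated on three dimensions and used the $\epsilon$-expansion \cite{AY}, simulations \cite{MC} and flow equations \cite{TE}. A related four-dimensional model was simulated in ref.~\cite{SH}. None of these methods bounds the terms it neglects. This matters because the competing phases differ by an amount exponentially small in the coupling, which is less than any finite order of the loop expansion.

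The rigorous analysis of four-dimensional scalar theories has dealt with the continuous transitions of the one-component and $O(N)$ models \cite{GK}. The closest rigorous result on discontinuous transitions is that of Biskup and Chayes \cite{BC}, who use infrared bounds to exclude a range of magnetizations. Their method needs a large dimension or a strong transition, and a discontinuity which is already present in mean field theory. We know of no earlier proof of the Coleman-Weinberg transition in a weakly coupled four-dimensional theory.

In this letter we give such a proof for small $g$ and small but fixed $\lambda/g$, and we determine the size of the discontinuity. We first define the model, recall the one-loop prediction and state the result. We then solve a truncated flow equation (statements (A), (B)) and bound its distance from the true theory (statement (C)). Finally we show that a small order parameter either vanishes or leads to a contradiction (statements (D), (E)).

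We consider a field $\vp=(\vp_1,\vp_2)$ on the lattice $\mathbb Z^4$, with $\rho_i=\frac12\vp_i^2$ and action
\be
S=\tfrac12(\vp,-\Delta\vp)+\sum_xV(\vp(x)),\qquad
V=\nu(\rho_1+\rho_2)+\frac\lambda2(\rho_1^2+\rho_2^2)+g\rho_1\rho_2 .
\ee
Here $\Delta$ is the nearest-neighbour Laplacian, and $V$ is the potential of ref.~\cite{BTW} with $\nu=-\mu^2$. The pressure and the order parameter are defined from tori of even side $N$,
\be
p(\nu,J)=\lim_{N\to\infty}N^{-4}\ln\int d\vp\,e^{-S+J\cdot\sum_x\vp(x)},\qquad
M(\nu)=\lim_{J\downarrow0}\frac{p(\nu,Je_1)-p(\nu,0)}{J},
\label{press}
\ee
where $e_1=(1,0)$. In the classical approximation $M$ is continuous.

With $t=\ln(1/k)$, which grows towards the infrared, the one-loop running couplings obey
\be
\frac{d\hat\lambda}{dt}=-\frac{9\hat\lambda^2+\hat g^2}{16\pi^2},\qquad
\frac{d\hat g}{dt}=-\frac{6\hat\lambda\hat g+4\hat g^2}{16\pi^2},\qquad
\hat\lambda(0)=\lambda,\quad\hat g(0)=g.
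\label{oneloop}
\ee
The ratio $\hat\kappa=\hat\lambda/\hat g$ satisfies $16\pi^2d\hat\kappa/dt=-\hat g(1-\hat\kappa)(1-3\hat\kappa)$, and $\hat g(1-3\hat\kappa)^3(1-\hat\kappa)^{-5}$ is conserved. For $\kappa=\lambda/g<1/3$ the coupling $\hat\lambda$ therefore vanishes at
\be
t_*=\frac{16\pi^2}{g}\;\frac{\kappa-5\kappa^2+8\kappa^3-4\kappa^4+\frac45\kappa^5}{(1-3\kappa)^3}.
\label{tstar}
\ee
This calculation is standard. Our result is that it governs the exact theory.

\medskip\noindent
{\bf Theorem.} {\it There are constants $\varepsilon,c,C>0$ such that, for all $0<g\le\varepsilon$ and $0<\lambda\le\varepsilon g$, there is a value $\nu_c$ with the following properties.
\begin{itemize}
\item[(i)] $M(\nu)=0$ for $\nu>\nu_c$, and $M(\nu)\ge c\,g^{-1/2}e^{-t_*}$ for $\nu\le\nu_c$.
\item[(ii)] If $\lambda\ge Cg^2$, the jump $M_c=M(\nu_c)$ also obeys $M_c\le Cg^{-1/2}e^{-t_*}$.
\item[(iii)] At $\nu_c$ there are translation invariant Gibbs states with $\la\vp\ra=0$ and with $\la\vp\ra=M_ce_1$. The discontinuity of $\partial p(\nu,0)/\partial\nu$ lies between $M_c^2/4$ and $M_c^2$.
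\item[(iv)] The susceptibility $\sum_x\la\vp(0)\cdot\vp(x)\ra_\nu$ stays bounded as $\nu\downarrow\nu_c$.
\end{itemize}}

\noindent
The state $\la\cdot\ra_\nu$ is constructed below. The unimproved one-loop exponent $16\pi^2\lambda/g^2$ differs from $t_*$ by about $64\pi^2\kappa^2/g$. Parts (i) and (ii) thus confirm the resummation of all leading logarithms.

The proof uses absolute constants $K$ (large), $\gamma$ and $c_0$ (small). After these we choose, in this order, $\delta$ small, $\Theta$ large and $\varepsilon$ small. Within the proof, the constants $c$, $C$ and those implied by $O(\cdot)$ never depend on $\delta,\Theta,\varepsilon$ or the couplings. In an inequality used to choose $K$, $\gamma$ or $c_0$, they do not depend on the constant being chosen. Distances $|x|$ are taken in the maximum norm.

We begin with two exact properties of the model. The first is that it is a ferromagnet in the variables $\chi_\pm=(\vp_1\pm\vp_2)/\sqrt2$. The quartic part of $V$ is
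\be
\frac{\lambda+g}{16}(\chi_+^4+\chi_-^4)-\frac{g-3\lambda}{8}\chi_+^2\chi_-^2 .
\label{rot}
\ee
For $g>3\lambda$ and non-negative sources for $\chi_\pm$, the Griffiths inequalities \cite{GI} therefore hold: $\la XX'\ra\ge\la X\ra\la X'\ra\ge0$ for all products $X,X'$ of the variables $|\chi_\pm(x)|$ and ${\rm sgn}\,\chi_\pm(x)$. In particular $M$ is non-increasing. By convexity the limit defining $M$ is an infimum of continuous functions, so $M$ is upper semicontinuous and hence continuous from the left. For $\nu>0$ the action at fixed $\vp_2$ is even in $\vp_1$ with Hessian at least $\nu$. The Brascamp-Lieb variance bound \cite{BL} then gives $p(\nu,Je_1)-p(\nu,0)\le J^2/2\nu$, so that $M(\nu)=0$ for $\nu>0$.

The second property is Gaussian domination \cite{FSS}. On an even torus, for any single-site potential and any $\theta$ with $\sum_x\theta(x)=0$, one has $\la e^{(\theta,\vp)}\ra\le e^{(\theta,(-\Delta)^{-1}\theta)/2}$.

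To use it we must control the constant mode. Since $\la\chi_+\ra$ increases when a source for $\chi_-$ is added, the derivative of $p$ at $J=0$ in the direction $(1,1)$ is at most $M$. By symmetry every subgradient $(a_1,a_2)$ at $J=0$ has $|a_1|+|a_2|\le M$. The subgradients at $Je_1$ have $a_1\ge M$, so they tend to $Me_1$ as $J\downarrow0$. The volume average of $\vp$ concentrates on the set of subgradients as $N\to\infty$. It therefore converges to $Me_1$ in probability if we use sources $J_Ne_1$ with $J_N\downarrow0$ slowly enough. Let $\la\cdot\ra_\nu$ be a limit point of these torus measures, whose moments are bounded uniformly in $N$ by the chessboard estimate \cite{FSS}. It is a translation invariant Gibbs state with $\la\vp\ra_\nu=Me_1$, and for every finitely supported $\theta$
\be
\la e^{(\theta,\vp-Me_1)}\ra_\nu\le e^{(\theta,G\theta)/2},\qquad G=(-\Delta)^{-1},\qquad 0\le G(x)\le\frac{C}{1+|x|^2}.
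\label{GD}
\ee

We now set up the flow. Define
\be
h=\delta/\sqrt g,\qquad L=e^{\delta h^2}=e^{\delta^3/g},\qquad \ell=2\lceil L^2\rceil+1,
\ee
and let $D$ be the largest even integer not exceeding $\delta/g$. Let $T$ be the cube $|x|<\ell/2$, regarded as a torus. For an auxiliary mass $m\in[L^{-1/2},2]$ we put, on $T$,
\be
A=-\Delta+m^2,\qquad P_s=e^{-sA},\qquad C_s=\int_0^sP_u\,du,\qquad k=k_s=(1+s)^{-1/2}=e^{-t}.
\ee
The flow will run up to $s_{\max}=L^2-1$, that is, up to $t=\delta^3/g$. Note that $d/dt=2k^{-2}d/ds$. We use the standard heat kernel estimates, valid for $s\le2L^2$ and $i\le4$ lattice derivatives:
\be
|\nabla^iP_s|\le Ck^{4+i},\qquad\sum_x|\nabla^iP_s(x)|e^{k|x|}\le Ck^i,\qquad
P_s(0)=\frac{e^{-sm^2}k^4}{16\pi^2}\,(1+O(k^2)).
\label{heat}
\ee
Write $\partial$ for the gradient with respect to the field, and $\Delta_P=(\partial,P\partial)$. Let $W_s$ solve the truncated Polchinski equation \cite{PO}
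\be
\frac{dW}{ds}=\Pi\left[\tfrac12\Delta_{P_s}W-\tfrac12(\partial W,P_s\partial W)\right],\qquad
W\big|_{s=0}=\sum_x\left(V(\vp(x))-\tfrac12m^2|\vp(x)|^2\right),
\label{flow}
\ee
where $\Pi$ keeps the terms of degree $2,4,\dots,D$. This is a finite system of ordinary differential equations. It retains the full momentum dependence and preserves all symmetries.

Denote by $W_n$ the part of degree $n$, and also its symmetric kernel. For $n\ge4$ let
\be
v_n=k^{n-4}\sum|W_n(0,x_2,\dots,x_n)|\,e^{k\,{\rm diam}\{0,x_2,\dots,x_n\}},
\ee
summed over $x_2,\dots,x_n$ and over all component indices. Let $v_4'$ be defined like $v_4$, with the weight $e^{k\,{\rm diam}}-1$. By symmetry $W_2=\sum_{x,y}b(x-y)\,\vp(x)\cdot\vp(y)$ with $b$ even. The running mass and the wave function renormalization are measured by
\be
r=k^{-2}\sum_xb(x),\qquad z=k^{-2}\sum_x|b(x)|(\cosh k|x|-1),\qquad w=|r|+z .
\ee

\medskip\noindent
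{\bf (A)} {\it As long as $|r|\le Kg$ and $s\le s_{\max}$,}
\be
v_n\le B_n:=(4/n)^3g\,(Kg)^{n/2-2},\qquad z\le g,\qquad v_4'\le CKg^2 .
\label{A}
\ee

To prove this we write
\[
(b*P)(x)=P(x)\sum_yb(y)+\tfrac12\sum_yb(y)\,[P(x+y)+P(x-y)-2P(x)].
\]
By (\ref{heat}) the bracket has weighted norm at most $C\min(k^2|y|^2,1)e^{k|y|}\le C(\cosh k|y|-1)$. Hence $\sum_x|(b*P_s)(x)|e^{k|x|}\le Ck^2w$. Splitting $P_s=P_{s/2}^2$, we see that $b*P_s*b$ has norm at most $Ck^4w^2$. We bound the loop term of (\ref{flow}) by the first estimate in (\ref{heat}) and the tree term by the second. With a dot for the upper right $t$-derivative, and $v_{D+2}=0$, this gives
\begin{align}
\dot v_n&\le-(n-4)v_n+Cn^2v_{n+2}+Cnwv_n+C\sum_{a+a'=n+2;\ a,a'\ge4}aa'\,v_av_{a'},\label{vn}\\
\dot v_4'&\le-v_4'+Cv_6+Cwv_4,\qquad \dot z\le Cv_4'+Cw^2,\label{zz}\\
\dot r&=2r+O(v_4+r^2).\label{rr}
\end{align}
The scaling terms in (\ref{zz}) follow from $ue^u\ge e^u-1$ and $u\sinh u\ge2(\cosh u-1)$.

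Initially $v_4=(\lambda+g)/4\le g/2$, while $v_4'$, $z$ and the higher $v_n$ vanish. Suppose that $v_n\le B_n$ and $z\le g$ up to some time. One has $\sum aa'B_aB_{a'}\le(C/K)nB_n$ and $n^2B_{n+2}\le K\delta\,nB_n$. For $K$ large and $\delta$ small, (\ref{vn}) then gives $\dot v_n\le-\frac n3v_n+\frac n6B_n$ when $n\ge6$, so that $v_n\le B_n/2$. We also obtain $v_4\le g/2+CK\delta^3g$, $v_4'\le CKg^2$ and $z\le CK^2\delta^3g$. All the assumed bounds are strictly improved, and (A) follows by continuity.

The mass is tuned by a shooting argument. We have $r(0)=(\nu-m^2)/2$. Say that $(\nu,m)$ escapes upwards or downwards if $r$ enters $[Kg,\infty)$ or $(-\infty,-Kg]$, respectively, before entering the other set and before $s_{\max}$. For large $K$, eq.~(\ref{rr}) shows that $r$ crosses $\pm Kg$ transversally and outwards. The two escape sets are therefore open and disjoint. We call all other pairs {\it admissible}; for them (A) holds up to $s_{\max}$. Put
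\be
k_1=e^{-t_*-\Theta},\qquad m_1=\sqrt g\,k_1 .
\ee
Since $t_*\le C\varepsilon/g$, we have $m_1\ge L^{-1/2}$ for small $\varepsilon$. This is the reason for our restriction on $\lambda/g$. Let $\nu_1$ be the supremum of those $\nu$ for which $(\nu,m_1)$ escapes downwards. Then $(\nu_1,m_1)$ is admissible and $|\nu_1-m_1^2|\le2Kg$. For $\nu\in[\nu_1,1]$ the pair $(\nu,2)$ escapes downwards and $(\nu,m_1)$ does not. By connectedness, {\it every $\nu\in[\nu_1,1]$ has an admissible $m\in[m_1,2]$.} From now on $(\nu,m)$ is admissible.

For the latent heat we also need the flow of the observable $|\vp(0)|^2$. Let $O_s$ start from this value and solve
\be
\frac{dO}{ds}=\tfrac12\Delta_{P_s}O-(\partial W,P_s\partial O),
\label{oflow}
\ee
with the terms of degree above $D$ omitted. Let $o_n=k^{n-2}\sum|O_n(x_1,\dots,x_n)|e^{k\,{\rm diam}\{0,x_1,\dots,x_n\}}$. Then $o_n$ obeys the linearized form of the inequality (\ref{vn}) for $v_{n+2}$. The same argument gives $o_n\le3B_{n+2}/g$ for $n\ge2$. It also shows that the quadratic part differs from $|\vp(0)|^2$ by a kernel of norm $O(\delta^3)$.

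We next need finer information along the axis $\vp_2=0$, where the potential is almost flat. Let $q_n$ be the value of $W_n$ per site on constant fields, and define $\lambda_t$ by $q_4(\vp_1,0)=\lambda_t\vp_1^4/8$. Let $W_n^{\rm ax}$ be the kernel with all indices equal to 1, and put
\be
a_n=k^{n-4}\sup\Big|\sum W^{\rm ax}_n(0,x_2,\dots,x_n)\,\psi^{(2)}(x_2)\cdots\psi^{(n)}(x_n)\Big|,\qquad
\alpha=g^2(1+|t-t_*|).
\ee
The supremum is over functions with $|\psi^{(i)}|\le1$ and $|\nabla\psi^{(i)}|\le k$. Note that $g^2\le\alpha\le2\delta^3g$.

\medskip\noindent
{\bf (B)} {\it For $k\ge m$,}
\be
\lambda_t=\hat\lambda(t)+O(g^2),\qquad a_n\le Cn\,\alpha B_n/g .
\label{B}
\ee
{\it In particular $|\lambda_t|\le C\alpha$. If $|t-t_*|\ge\Theta$, then $\lambda_t$ has the sign of $t_*-t$ and $|\lambda_t|\ge c\alpha$.}

\medskip
By (A), $W_6(s)$ equals $-\frac12\int_0^s(\partial W_4,P_u\partial W_4)(u)\,du$ up to a kernel of norm $O(g^3k^{-2})$. We insert this into the flow of $q_4$, at a constant field of length one. Let $\mathcal H$ be the Hessian of $W_4(u)$ at that field. Then
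\begin{align}
\frac{dq_4}{ds}={}&-\frac1{2|T|}\int_0^s\Big[{\rm Tr}(\mathcal HP_u\mathcal HP_s)+(\partial W_4,P_u\partial\Delta_{P_s}W_4)(u)\Big]du\nonumber\\
&-e^{-sm^2}\partial q_2\cdot\partial q_4+O(g^3k^2).
\end{align}
The operator $\mathcal H$ is a convolution with $\sum_x\mathcal H(x)=\partial^2q_4(u)$ and $\sum_x|x||\mathcal H(x)|\le Cg^2/k_u$. Since $|\nabla P_s|$ and $|\nabla P_{s+u}|$ are $O(k^5)$, replacing $\mathcal H$ by its local part costs $O(g^3k^2)$. So does replacing $q_4(u)$ by $q_4(s)$, because their difference is $O(g^2\ln(k_u/k))$. With $c_s=\int_0^se^{-um^2}du$ we find
\begin{align}
\frac{dq_4}{ds}={}&-\tfrac12{\rm tr}(\partial^2q_4)^2\int_s^{2s}P_u(0)\,du\nonumber\\
&-\partial q_4\cdot\partial\Big[\tfrac12c_sP_s(0)\,{\rm tr}\,\partial^2q_4+e^{-sm^2}q_2\Big]+O(g^3k^2).
\end{align}
In the same way $dq_2/ds=\frac12P_s(0)\,{\rm tr}\,\partial^2q_4+O(g^2k^4)$, so the last bracket is $d(c_sq_2)/ds+O(g^2k^2)$. It is removed by passing to $Q=q_4+c_s\,\partial q_2\cdot\partial q_4=q_4+O(g^2)$. Using (\ref{heat}) for $P_u(0)$, we obtain
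\be
\frac{dQ}{dt}=-\frac1{32\pi^2}{\rm tr}(\partial^2Q)^2+O\!\left(g^3+g^2k^2+g^2m^2/k^2\right).
\ee
The leading term is exactly (\ref{oneloop}). For $k\ge m$ the error integrates to $O(g^2)$, and the Lipschitz constant is $O(g)$ over a time at most $\delta^3/g$. Gronwall's inequality gives the first part of (\ref{B}). The last assertions of (B) follow because $cg^2\le-d\hat\lambda/dt\le Cg^2$ on this time interval.

For the second part of (\ref{B}), note that $a_4\le|\lambda_t|/8+Cv_4'\le C\alpha$. A tree term whose external indices all equal 1 has internal index 1, by the symmetry $\vp_2\to-\vp_2$. Moreover, $P_s$ maps functions bounded by one into a fixed multiple of our class of test functions, and this class shrinks as $t$ grows. Hence $a_n$ obeys (\ref{vn}) with every $v$ except $v_{n+2}$ replaced by $a$. Suppose that $\tilde a_n=a_ng/(n\alpha B_n)\le C_1$ for all $n$. In each product we use this bound for one factor and (A) for the other. Since $|\dot\alpha|\le\alpha$ and $\alpha\ge g^2$, we get for $n\ge6$
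\be
\frac{d\tilde a_n}{dt}\le-(n-5)\tilde a_n+Cn\,[K+C_1(w+1/K)].
\ee
For $K$ large, and then $C_1$ large, this gives $\tilde a_n\le C_1/2$. Continuity completes the proof of (B).

We now compare the truncated flow with the true theory. The method is to treat the error of an approximate effective force as a remainder, as in the flow approach to singular stochastic equations \cite{DU}; see ref.~\cite{FE} for a recent use of high truncation orders in four dimensions, and ref.~\cite{BBD} for the stochastic form of the Polchinski equation. Here the remainder will be controlled by (\ref{GD}). No stability of $W_s$ is needed, which allows us to pass beyond the zero of $\lambda_t$.

Fix arbitrary values of $\vp$ on the outermost layer of the cube $T$. Let $\vp$ be distributed inside according to the action $S-(j,\vp)$, with a source $j$. Choose a background $\bar\vp$ and put $\eta=\vp-\bar\vp$. With an independent Brownian motion $\mathcal B$, define the averaged field by $d\psi_u=(j-A\psi_u)du+P_{u/2}\,d\mathcal B_u$ and $\psi_0=\vp$. Explicitly,
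\be
\psi_u=\bar\psi_u+P_u\eta+\xi_u,\qquad\bar\psi_u=P_u\bar\vp+C_uj,
\label{psi}
\ee
where $\xi_u$ is an independent centred Gaussian field of covariance $P_uC_u$. The expectation $\E$ refers to $\vp$ and $\mathcal B$. We set $f_s=\partial W_s$ and
\begin{gather}
\|\psi\|_u=\max_{x\in T,\ i\le2}k_u^{-1-i}|\nabla^i\psi(x)|,\qquad Z=\sup_{u\le s_{\max}}\|P_u\eta\|_u,\nonumber\\
Y=\exp(3\gamma Z^2-\gamma h^2/5).
\end{gather}

\medskip\noindent
{\bf (C)} {\it Let $s\le s_{\max}$, $|j|\le h$, and $\|\bar\psi_u\|_u\le h/2$ for all $u\le s$. Then, for all boundary values and all $|x|\le L$,}
\be
\big|\E[(j-A\vp)(x)-f_s(x,\psi_s)]\big|\le\E Y,\qquad
\big|\E[\,|\vp(0)|^2-O_s(\psi_s)]\big|\le\E Y .
\label{C}
\ee
{\it The event $\|\psi_s\|_s>h$ contributes at most $\E Y$ to $\E f_s$ and to $\E O_s$, even if all monomials are replaced by their absolute values.}

\medskip
We impose the boundary values through a quadratic pinning potential on the outer layer. Its strength is sent to infinity at the end, and (\ref{C}) passes to this limit by dominated convergence. The law of $\vp$ is then proportional to $e^{-U_0}$ times the Gaussian measure with mean $A^{-1}j$ and covariance $A^{-1}$. Here $U_0$ is the initial value of $W$ plus the pinning potential.

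Under the Gaussian measure, $\psi_u-\psi_s$ is independent of $\psi_s$ for $u<s$ and has covariance $C_s-C_u$. Put $e^{-U_s}=\exp(\frac12\Delta_{C_s})e^{-U_0}$ and $F_s=\partial U_s$. For any polynomial $X$ it follows that
\[
\E[X(\psi_u)|\psi_s]=\Big(e^{U_s}\exp(\tfrac12\Delta_{C_s-C_u})\,e^{-U_u}X\Big)(\psi_s).
\]
Differentiation and Gaussian integration by parts give, respectively,
\begin{align}
\frac d{du}\E[X_u(\psi_u)|\psi_s]&=\E\Big[\frac{dX_u}{du}-\tfrac12\Delta_{P_u}X_u+(\partial X_u,P_uF_u)\,\Big|\,\psi_s\Big],\label{ito}\\
F_s(\psi_s)&=\E[C_s^{-1}(\psi_s-\vp)|\psi_s]=\E[\,j-A\vp+C_s^{-1}\xi_s\,|\,\psi_s].\label{force}
\end{align}
Each entry of $C_s^{-1}\xi_s$ has variance at most $1/s$. Let $R_u=F_u-f_u$, and let $e_u$ be the gradient of the part of $\frac12(\partial W,P_u\partial W)$ of degree above $D$. At sites $x$ outside the outer layer we have $R_0(x)=0$. Applying (\ref{ito}) to $f_u(x)$ and using $F_s=\E[F_0|\psi_s]$, we obtain at these sites
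\be
R_s(x)=-\E\Big[\int_0^s\big(e_u(x)+(\partial f_u(x),P_uR_u)\big)du\,\Big|\,\psi_s\Big].
\label{R}
\ee

On the event $\|\psi_u\|_u\le h$, statement (A) gives $|e_u|\le L^C(K\delta^2)^{D/2}\le L^Ce^{-D}$. On the same event the kernel $\partial f_uP_u$ is dominated by a deterministic kernel, whose norm with weight $e^{k_u|x-y|}$ is at most
\[
Ck_u^2\Big(w+\sum_{n\ge4}n^2B_nh^{n-2}\Big)\le C\delta^2k_u^2\le k_u^2 .
\]
For arbitrary $\psi$, each polynomial that occurs, and each product of two of them, is bounded term by term by
\be
L^C\max(1,Kg\|\psi\|_u^2)^{2D}\le L^Ce^{C\delta\|\psi\|_u^2}.
\label{crude}
\ee
Let $Z_u=Z+\|\xi_u\|_u$, so that $\|\psi_u\|_u\le h/2+Z_u$. The numbers $e^{-D}$ and $e^{-L}$, and the indicator of $\|\psi_u\|_u>h$, are all at most $e^{\gamma(Z_u^2-h^2/4)}$. By (\ref{heat}), $\|\xi_u\|_u$ is bounded by a maximum of $L^C$ Gaussian variables of bounded variance. Hence $\E\exp(5\gamma\|\xi_u\|_u^2)\le L^C$ for small $\gamma$. We bound $F_u$ by (\ref{force}), using $|j-A\vp|\le C(h+Z)$. Every term that carries one of the three small factors thus has expectation at most $(1+u^{-1/2})\mathcal E$, where
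\[
\mathcal E=L^C\,\E\exp(3\gamma Z^2-\gamma h^2/4).
\]

Now let $\varrho(u)=\max_xe^{-|x|/L}\,\E|R_u(x)|$. On the outer layer the weight is at most $e^{-L}$. At the other sites we use (\ref{R}) and $k_u\ge1/L$. Enlarging the power of $L$ in $\mathcal E$, we get
\be
\varrho(u)\le(1+u^{-1/2})\mathcal E+\int_0^u\frac{\varrho(u')}{1+u'}\,du'.
\ee
Gronwall's inequality gives $\varrho(u)\le L^C(1+u^{-1/2})\mathcal E$. Inserting this in (\ref{R}) yields $\E|R_s(x)|\le L^C\mathcal E$ for $|x|\le L$. This is less than $\E Y$, because $L^C=e^{C\delta h^2}\le e^{\gamma h^2/20}$. Since $\E F_s=\E[j-A\vp]$, the first bound in (\ref{C}) follows. For the second we apply (\ref{ito}) to $O_u$. By (\ref{oflow}) the right-hand side consists of $(\partial O_u,P_uR_u)$ and the omitted terms of high degree, and both are bounded as above. The last assertion of (C) follows from (\ref{crude}) in the same way.

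To apply (C) we need the expectation of $Y$. Up to a constant factor, the supremum in $Z$ may be restricted to a grid of spacing $L^{-3}$ containing $u=0$. Hence $Z\le C\max_\theta|(\theta,\eta)|$, where $\theta$ runs over at most $L^C$ functions supported in the cube. By (\ref{heat}) each of them has $|\theta|\le Ck_u^3$ and $\sum|\theta|\le C/k_u\le CL$ for some $u$, so that $(\theta,G\theta)\le C$. Suppose a state satisfies $\la e^{(\theta,\eta)}\ra\le e^{I+(\theta,G\theta)/2}$ for all finitely supported $\theta$, with some $I\ge0$. Averaging this bound over Gaussian linear combinations of functions $\theta_i$ gives
\be
\Big\la\exp\Big(\frac a2\sum_i(\theta_i,\eta)^2\Big)\Big\ra\le e^I\det(1-a\Gamma)^{-1/2},\qquad\Gamma_{ii'}=(\theta_i,G\theta_{i'}),
\label{HS}
\ee
for $0\le a\|\Gamma\|<1$. For small $\gamma$ and $I\le\gamma h^2/20$ we conclude that
\be
\la Y\ra\le e^{-\gamma h^2/10}\le L^{-100},\qquad
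\la|(\theta,\eta)|^n\ra\le C_n\,[(1+I)(\theta,G\theta)]^{n/2}.
\label{mom}
\ee

The additive error in (C) cannot by itself distinguish a very small order parameter from zero. This is done by the next statement.

\medskip\noindent
{\bf (D)} {\it Let $\nu\in[\nu_1,1]$. If $M(\nu)\le c_0hm$, then $M(\nu)=0$, and the susceptibility is bounded by a number that depends only on $\ell$.}

\medskip
We use (C) with $j=0$, $\bar\vp=Me_1$ and $s=s_{\max}$. Its hypothesis holds for $c_0\le1/6$, because $m\sqrt{1+u}\,e^{-um^2}\le3$. Since $s_{\max}m^2\ge L/2$, every term of $\psi_s$ in (\ref{psi}) carries a factor $e^{-L/4}$. Together with $f_s(x,0)=0$ and (\ref{crude}), this gives $\E|f_s|\le\E Y$. Thus $|A\,\E\vp(x)|\le2\E Y$ for $|x|\le L$. The maximum principle for $A$ on this smaller cube yields, for all boundary values on $T$,
\be
|\E\vp(0)|\le2m^{-2}\,\E Y+Ce^{-cmL}\,\E\max_x|\vp(x)|\le L^C\,\E Y .
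\label{onepoint}
\ee
Take sites $x_1,\dots,x_n$ such that the cubes $x_i+T$ are disjoint, and let $Y_i$ be the translate of $Y$ to $x_i+T$. Given the outer layers, the interiors of the cubes are independent. By (\ref{onepoint}),
\be
\la\chi_+(x_1)\cdots\chi_+(x_n)\ra_\nu\le L^{Cn}\la Y_1\cdots Y_n\ra_\nu .
\label{prod}
\ee

Given $|\chi_+|$ and $\chi_-$, the signs $\sigma$ of $\chi_+$ form a ferromagnetic Ising model. We use its random cluster representation \cite{ES} on the tori which approximate $\la\cdot\ra_\nu$. For even $n$, the probability that $x_1,\dots,x_n$ lie in one cluster is at most $\la\prod\sigma(x_i)\ra$. By the Griffiths inequalities this is at most $C^n\la\prod\chi_+(x_i)\ra$. Here we used that $\la|\chi_+|\ra$ is at least its value for a decoupled site, which is bounded below.

We select the sites by the binary tree construction of ref.~\cite{RA}. Let $\ell_i=10^i\ell$. Say that a path crosses $(x,i)$, with $x\in\ell_i\mathbb Z^4$, if it has a site within distance $\ell_i$ of $x$ and another beyond distance $2\ell_i$. A path crossing $(x,i+1)$ has sites at distances $\ell_{i+1}$ and $2\ell_{i+1}$ from $x$. Rounding them to $\ell_i\mathbb Z^4$ gives $x',x''$ with $|x'-x''|\ge9\ell_i$, such that the path crosses $(x',i)$ and $(x'',i)$. We start from $(0,q)$ with $q\ge1$, iterate down to level zero, and pick a site of the path within $\ell_0$ of each final point.

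This produces $n=2^q$ sites in one of at most $(C\ell^4)^n$ configurations. The sites descending from $(x',i)$ lie within $2.3\,\ell_i$ of $x'$. Seen from any one site, the others therefore fall into groups of $2^i$ sites at distance at least $4\ell_i$, for $0\le i<q$. The cubes are disjoint, and with one function $\theta$ in each cube
\[
\|\Gamma\|\le C+C\sum_i2^iL^2/\ell_i^2\le C.
\]
By (\ref{HS}) with $I=0$, the right-hand side of (\ref{prod}) is at most $(L^Ce^{-\gamma h^2/5})^n$. In the limit $N\to\infty$, the probability that the cluster of the origin reaches beyond distance $2\ell_q$ is thus at most $e^{-2^q}$.

The probability that a site within that distance is joined directly to the source tends to zero with $J_N$. The Schwarz inequality now bounds $\la\chi_+(0)\ra_\nu$ by $\la\chi_+^2\ra_\nu^{1/2}e^{-2^{q-1}}$ for every $q$, so $M=0$. It then gives $0\le\la\chi_+(0)\chi_+(x)\ra_\nu\le Ce^{-2^{q-1}}$ for $|x|>2\ell_q$, which is summable. The same holds for $\chi_-$, and (D) is proved.

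We come to the Coleman-Weinberg instability itself. As in ref.~\cite{BC} we exclude a range of values of $M$, here by showing that a negative $\lambda_t$ violates (\ref{GD}).

\medskip\noindent
{\bf (E)} {\it Let $m\le k\le1$ and $H=c_0hk$. If $M(\nu)=H$, then $|t-t_*|<\Theta$ and $m^2\le\delta^2k^2$. Moreover, $M(\nu_1)\ne0$.}

\medskip
We treat two cases together. In the first, $M=H$. In the second, which we want to exclude, $M=0$ and $(\nu,m,k)=(\nu_1,m_1,k_1)$. Fix a smooth function $\beta:\mathbb R^4\to[0,1]$, supported in $|x|\le1$, with $\beta(0)=1$. For $a\in[0,1]$ put
\be
\beta_a(x)=aH\beta(kx),\qquad\bar\vp=(M+\beta_a)e_1,\qquad j=-\Delta\beta_a\,e_1 .
\ee
Let $\la\cdot\ra_a$ be the state $\la\cdot\ra_\nu$ reweighted by $e^{(j,\vp)}$, and define
\be
I(a)=\tfrac12(j,Gj)-\ln\la e^{(j,\vp-Me_1)}\ra_\nu .
\ee
By (\ref{GD}) and Jensen's inequality, $0\le I\le\frac12(j,Gj)\le Cc_0^2h^2$. Since $Gj=\beta_ae_1$, eq.~(\ref{GD}) also gives $\la e^{(\theta,\eta)}\ra_a\le e^{I+(\theta,G\theta)/2}$. Furthermore
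\be
\bar\psi_u=(e^{-um^2}M+\beta_a-m^2C_u\beta_a)\,e_1
\label{bar}
\ee
has $\|\bar\psi_u\|_u\le Cc_0h$ for $u\le s$. For small $c_0$ both (C) and (\ref{mom}) therefore apply. We average (C) over the boundary values in the state $\la\cdot\ra_a$.

We evaluate the first component of $f_s$ on the event $\|\psi_s\|_s\le h$. There are five contributions.
\begin{itemize}
\item $W_2$ gives $O(whk^3)=O(\delta^{-2}g^2H^3)$, by a second-difference expansion of $\psi_s$.
\item The non-local part of $W_4^{\rm ax}$ gives $O(v_4'h^3k^3)=O(g^2H^3)$.
\item The kernels $W_n^{\rm ax}$ with $n\ge6$ give at most $k^3\sum_nna_nh^{n-1}=O(\delta^2\alpha H^3)$, by (B).
\item Every term not on the axis contains at least two factors of the second component of $\psi_s$. Their second moments are $O(k^2(1+I))$ by (\ref{mom}). The expectation of these terms is $O(k^3(1+I)\sum_nnB_nh^{n-3})=O(\delta^{-2}g^2(1+I)H^3)$.
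\item The local quartic term gives $\frac12\lambda_t\psi_{s,1}(x)^3$. By (\ref{mom}), replacing $\psi_s$ by $\bar\psi_s$ changes its expectation by $O(\alpha H^2k\sqrt{1+I})$.
\end{itemize}
For the last term we use $\alpha\le g$ and
\be
k\sqrt{1+I}\le CH\min\big(1,\ \delta^2+\delta^{-4}g(1+I)\big).
\label{amgm}
\ee
Keeping only first components from now on, we have for $|x|\le L$
\be
\la(j-A\vp)(x)\ra_a=\tfrac12\lambda_t\bar\psi_s(x)^3+O(\mathcal R_aH^3),\qquad
\mathcal R_a=\delta^2\alpha+\delta^{-4}g^2(1+I(a)).
\label{eos}
\ee

At $a=0$ the left-hand side is $-m^2M$, and $I(0)=0$. In the first case this implies $m^2\le C(\alpha+\delta^{-4}g^2)H^2$. In the second case $m^2=gk^2=O(\delta^{-2}g^2H^2)$, so the same bound holds. In both cases it follows that $m^2\le\delta^2k^2$, and (\ref{bar}) gives $\bar\psi_s=\bar\vp+O(\delta^2H)$. We obtain in both cases
\be
m^2=-\tfrac12\lambda_tM^2+O(\mathcal R_0H^2).
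\label{gap}
\ee
If $M=H$ and $t\le t_*-\Theta$, then $\lambda_t\ge c\alpha$ and $\mathcal R_0\le(\delta^2+\delta^{-4}/\Theta)\alpha$. Eq.~(\ref{gap}) gives $m^2<0$, which is impossible.

It remains to exclude $t\ge t_*+\Theta$, which covers the second case. Now $\lambda_t\le-c\alpha$. Differentiating $I$, with $d\beta_a/da=\beta_1$, we find
\be
I'(a)=\big(\beta_1,\ \la j-A\vp\ra_a+m^2\la\vp\ra_a\big).
\ee
The sum $\sum_x\beta_1(x)$ lies between two constant multiples of $Hk^{-4}$. By (\ref{mom}), $(\beta_1,\la\eta\ra_a)=O(k\sqrt{1+I})\sum_x\beta_1(x)$. After multiplication by $m^2$ this is absorbed in the error of (\ref{eos}), by (\ref{amgm}). Eqs.~(\ref{eos}) and (\ref{gap}) then give
\be
I'(a)=\sum_x\beta_1(x)\left[\tfrac12\lambda_t\,\bar\vp\,(\bar\vp^2-M^2)+O(\mathcal R_aH^3)\right].
\ee
We have $\bar\vp(\bar\vp^2-M^2)\ge\beta_a^3$ and $\delta^{-4}g^2H^4k^{-4}=c_0^4$. With $\Lambda=\alpha H^4k^{-4}\ge c_0^4\delta^4\Theta$, it follows that
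\be
I'(a)\le\Lambda\,(C\delta^2-ca^3)+C(1+I(a)),\qquad I(0)=0 .
\ee
Hence $I(1)\le\Lambda(C\delta^2-c)+C$. This is negative for small $\delta$ and large $\Theta$, in contradiction with $I\ge0$. Statement (E) is proved.

We can now prove the theorem. For $\nu\in[\nu_1,1]$ choose an admissible $m\ge m_1$, and define $k$ by $M(\nu)=c_0hk$. If $M(\nu)>0$, then $k>m$ by (D). By (E), either $k>1$ or $|\ln(1/k)-t_*|<\Theta$. In both situations $k>k_1$. On $[\nu_1,1]$ the order parameter therefore takes no value in $(0,c_0hk_1]$. It is positive at $\nu_1$ by (E), vanishes for $\nu>0$, and is non-increasing and continuous from the left. With $\nu_c=\sup\{\nu:M(\nu)>0\}$ this proves (i), since
\[
c_0hk_1=c_0\delta e^{-\Theta}\,g^{-1/2}e^{-t_*}.
\]
Part (iv) follows from (D).

For (ii), the same alternative shows that $M_c\le c_0he^{\Theta-t_*}$ unless $M_c>c_0h$. In the latter case we use the exact field equation $\la\partial V/\partial\vp_1\ra_{\nu_c}=0$. With (\ref{GD}) and $\nu_c\ge\nu_1\ge-2Kg$ it gives
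\be
0=\nu_cM_c+\tfrac12\lambda\la\vp_1^3\ra+\tfrac12g\la\vp_1\vp_2^2\ra\ \ge\ \tfrac12\lambda M_c^3-Cg(M_c+1).
\ee
This forces $\lambda\le C\delta^{-2}g^2$, which the hypothesis of (ii) excludes.

For (iii), let $\nu$ tend to $\nu_c$ from below and from above, through points where $p(\cdot,0)$ is differentiable. At such points $\la\rho_1+\rho_2\ra_\nu=-\partial p/\partial\nu$, by convexity. Along subsequences we obtain two translation invariant Gibbs states at $\nu_c$. They satisfy (\ref{GD}) with $M=M_c$ and $M=0$, and they realize the two one-sided derivatives of $p$. If $M_c>c_0h$, eq.~(\ref{GD}) shows that their values of $\la|\vp|^2\ra$ differ by $M_c^2+O(1)$. Otherwise $M_c=c_0hk$ with $m<k\le1$, and $m^2\le\delta^2k^2$ by (E). We apply the second bound in (\ref{C}) to both states at this scale, with $j=0$ and the same flow. The terms of $O_s$ of degree $n\ge4$ contribute at most $k^2\sum_no_nh^n=O(\delta^2M_c^2)$. Therefore
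\be
\la|\vp(0)|^2\ra=O_s(0)+M^2+O(\delta^2M_c^2),\qquad M\in\{0,M_c\}.
\ee
The constant $O_s(0)$ is common to both states. The jump of $\la\rho_1+\rho_2\ra$ is thus $\frac12M_c^2(1+O(\delta^2))$, which completes the proof.

In conclusion, the four-dimensional two-scalar model has a first order transition throughout the region $0<\lambda\le\varepsilon g$, $g\le\varepsilon$. For $\lambda\ge Cg^2$ the jump of the order parameter and the latent heat are fixed, up to bounded factors, by the exponent (\ref{tstar}). At fixed $\lambda/g$ this covers transitions that are weaker than any power of the coupling. The rotation (\ref{rot}) carries the theorem over to the couplings $\lambda'=(\lambda+g)/2$, $g'=(3\lambda-g)/2$. This is the second region of ref.~\cite{BTW}, near $g'=-\lambda'$, where the field orders between the axes.

We have not computed $\varepsilon$, and the proof does not reach the remaining range $\varepsilon g<\lambda<g/3$, where ref.~\cite{BTW} also predicts a first order transition. Our truncation error is of order $e^{-c/g}$ and has to be smaller than a power of $e^{-t_*}$. Since $gt_*$ diverges as $\lambda/g\to1/3$, closing this gap would require the contributions of large fields to be renormalized rather than only bounded.

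\end{document}
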